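\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sub}{\mathrm{Sub}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Sing}{\mathrm{Sing}\,}
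\newcommand{\Con}{\mathrm{Con}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tensor}{\otimes}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{Rational equivariant cohomology theories from Borel cochains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Greenlees obtained an algebraic model for rational $SU(3)$-spectra by
dividing the subgroups into blocks and assembling models for the blocks.
We give a direct proof that rational $SU(3)$-spectra are Quillen
equivalent to the differential graded objects of an abelian category of
sheaves. It uses no classification of subgroups and none of the earlier
algebraic models. The equivalence comes from the Borel cochains of fixed
point sets, and the same proof works for every compact Lie group.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
Greenlees conjectured \cite{AGconj} that rational $G$-spectra are always
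modelled by an abelian category $\cA(G)$ of sheaves over the subgroups of
$G$. The stalk at $K$ should be a module over $H^*(BW_G^e(K))$ with an
action of $W_G^d(K)$, and the Localization Theorem should relate the stalks
along cotoral inclusions. The main result of \cite{su3q} is the conjecture
for $SU(3)$ and its subgroups. We prove it in the following form.

\begin{thm}\label{thm:main}
Let $G$ be $SU(3)$, a closed subgroup of it, or any other compact Lie group,
and let $\cA(G)$ be the graded abelian category of
Definition \ref{defn:A}. There is a chain of Quillen equivalences
$$\mbox{rational $G$-spectra}\;\simeq_Q\;\mbox{DG-}\cA(G),$$
where on the right the weak equivalences are the homology isomorphisms and
the cofibrations are the monomorphisms.
\end{thm}

For $SU(3)$ we check in Section \ref{sec:su3} that $\cA(G)$ is the product
of the standard models of the blocks, after making two points in their
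definition precise. We do not consider the injective dimension of $\cA(G)$,
or monoidal model structures on DG-$\cA(G)$.

\subsection{Strategy}
A finite $G$-complex $X$ gives a family of modules $H^*_T(X^K)$, where $K$ is
a subgroup and $T$ is a maximal torus of $W_G(K)$. The set $X^K$ is locally
constant in $K$, so these form a sheaf for the Hausdorff topology. We
define $\cA(G)$ by writing down the structure that this sheaf carries.

We then construct a cochain model for $H_T^*$ that is strictly functorial
and is strictly an algebra over $H^*(BT)$. This lifts the sheaf to the
cochain level, with no formality theorem left to prove. The universal
property of $G$-spectra extends the lift to a monoidal functor $F$. One
calculation (Proposition \ref{prop:key}) shows that $F$ is an equivalence
onto the DG sheaves with homology in $\cA(G)$. Some homological algebra
identifies these with the DG objects of $\cA(G)$.

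\subsection{Associated work}
The proof in \cite{su3q} classifies the subgroups of $SU(3)$ and analyses
their fusion and normalizers. It then appeals to
\cite{t2wqalg,gq1,t2wqmixed,u2q}, to the model for free spectra
\cite{gfreeq2}, and to the toral model \cite{AGtoral,gtoralq}, which builds
on the torus theorem of Greenlees and Shipley \cite{tnqcore}. The proof of
Theorem \ref{thm:main} uses none of these results. Later work treats blocks
with finite Weyl groups \cite{gqwf} and begins the case of $Sp(2)$
\cite{sp2}. A general definition of $\cA(G)$ is announced in \cite{su3q} as
being in preparation. We know of no earlier proof for general $G$.

Many of the ideas are borrowed. Cotoral flags, the rings attached to them,
descent from maximal tori, the objects $fI$ and the filtration by dimension
are due to Greenlees \cite{tnq1,AGs,AGtoral}. Our equivariant sheaves are a
variant of the Weyl sheaves of \cite{BS,gqwf}. Defining a theory on
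$G$-spaces and then inverting spheres is the method of Gepner and Meier
\cite{GM}. The cochain model is a rational polynomial version of the
simplicial sheaf of connections of Freed and Hopkins \cite{FH}.

\subsection{Quoted results}
We use the foundations of sheaf theory, of Sullivan's polynomial forms
$A_{PL}$ \cite{FHT}, and of equivariant stable homotopy theory \cite{LMS}.
We also use the following.

\begin{itemize}
\item[(T1)] The space $\sub(G)$ is compact \cite[IV.3]{tD}. Any subgroup
close enough to $H$ is conjugate into $H$ by an element as close to $1$ as
we please (Montgomery--Zippin, see \cite[II.5.6]{Bredon}). Compact smooth
$G$-manifolds are finite $G$-complexes \cite{Illman}.

\item[(T2)] Let $T$ be a torus and $Z,Z'$ finite $T$-complexes. For any map
of tori $T'\to T$, Borel cochains satisfy the Eilenberg--Moore formulae
$$C^*_T(Z)\tensor^L_{C^*(BT)}C^*_T(Z')\simeq C_T^*(Z\times Z'),\qquad
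C^*(BT')\tensor^L_{C^*(BT)}C_T^*(Z)\simeq C^*_{T'}(Z).$$
For a subtorus $S$, the map $H_T^*(Z)\to H_T^*(Z^S)$ is an isomorphism
after inverting the elements of $H^2(BT)$ that are non-zero on $S$
\cite[III.3]{tD}.

\item[(T3)] (Borel) If $W$ is a connected compact Lie group with maximal
torus $T$, then $H^*(BW)$ is the ring of Weyl invariants in $H^*(BT)$. It is
polynomial, $H^*(BT)$ is finite and free over it, and
$H_T^*(Z)=H^*(BT)\tensor_{H^*(BW)}H_W^*(Z)$ for any $W$-space $Z$.

\item[(T4)] A colimit preserving symmetric monoidal functor from based
$G$-spaces to a presentably symmetric monoidal $\infty$-category extends
to such a functor on $G$-spectra, provided it makes the representation
spheres invertible \cite[Corollary C.7]{GM}.

\item[(T5)] Combinatorial model categories with equivalent underlying
$\infty$-categories are connected by Quillen equivalences (\cite{Dugger} and
\cite[A.3.7.7]{HTT}). Rational $G$-spectra are Quillen equivalent to a
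combinatorial model category, namely modules over a spectral category
\cite[3.3.3]{SS}.
\end{itemize}

\subsection{Organization}
Section \ref{sec:flags} describes the spaces on which the sheaves live, and
Section \ref{sec:abelian} defines $\cA(G)$. Section \ref{sec:borel}
constructs $F$, and Section \ref{sec:models} proves Theorem \ref{thm:main}.
Section \ref{sec:su3}, which is not needed for the proof, makes the
comparison with \cite{su3q}.

\subsection{Notation}
The compact Lie group $G$ has rank $r$. Subgroups are closed, and $\sub(G)$
has the Hausdorff metric of a bi-invariant metric on $G$. Gothic letters
denote Lie algebras. The group $W_G(K)=N_G(K)/K$ has identity component
$W_G^e(K)$ and component group $W_G^d(K)$. We call $K$ \emph{cotoral} in $L$
if it is normal and $L/K$ is a torus. Coefficients are rational, modules are
graded, and $H^n=H_{-n}$. A module over a polynomial ring is \emph{torsion}
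if each element is killed by a power of the augmentation ideal. We write
$\Sp^G_\Q$ for the $\infty$-category of rational $G$-spectra, $\map$ for
mapping spectra and $[-,-]_*$ for their homotopy groups.

\section{Flags of subgroups}
\label{sec:flags}

We equip each subgroup with a maximal torus of its Weyl group. All the rings
we meet are then built from the cohomology of classifying spaces of tori.

\subsection{Spaces of flags}
A \emph{point} is a pair $x=(K,L)$ with $K$ cotoral in $L$ and $W_G(L)$
finite. Put $T_x=L/K$ and $\dim x=\dim K$. The Lie algebra of $W_G(K)$ is
$(\fg/\fk)^K$, and that of $W_G(L)$ is $(\fg/\fk)^L/(\fl/\fk)$. Finiteness of
$W_G(L)$ therefore says exactly that $T_x$ is a maximal torus of $W_G(K)$.
Hence the space $Y\subseteq\sub(G)^2$ of points has one $G$-orbit for each
conjugacy class of subgroups $K$.

Write $(K,L)\leq(K',L)$ if $K'/K$ is a subtorus of $L/K$. Let $Y_\bullet$ be
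the nerve of this partial order. Thus $Y_s\subseteq Y^{s+1}$ is the space of
\emph{flags}
$$z=(x_0\leq\cdots\leq x_s)=(K_0,\ldots,K_s;L).$$
We write $z'\subseteq z$ if $L'\subseteq L$ and $K_i'\subseteq K_i$ for all
$i$, and $G_z$ for the stabilizer of $z$.

\begin{lemma}\label{lem:fix}
If $X$ is a finite $G$-complex, then $X^K=X^H$ for all $K\subseteq H$ close
enough to $H$.
\end{lemma}

\begin{proof}
The proper isotropy groups of the $H$-space $X$ fall into finitely many
$H$-conjugacy classes. They and their subgroups are therefore bounded away
from $H$.
\end{proof}

\begin{lemma}\label{lem:flags}
(a) The space $Y_s$ is compact.

(b) Let $U$ be the set of $z'\subseteq z$ at distance less than $\epsilon$
from $z$. For small $\epsilon$, the map $G\times_{G_z}U\to Y_s$ is an open
embedding. We call $U$ a \emph{slice} and $GU$ a \emph{tube}.

(c) If $x'\subseteq x$ then $T_{x'}\to T_x$ is onto.

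(d) Every point near $x$ is conjugate to $x$ or has smaller dimension. The
space $Y_s/G$ is totally disconnected.
\end{lemma}

\begin{proof}
Suppose $z=(K_0,\ldots,K_s;L)$ is any tuple with the $K_i$ normal in $L$.
A flag $z'$ close to $z$ can be conjugated by a small element so that
$z'\subseteq z$. Indeed, (T1) arranges $L'\subseteq L$, and then the image of
$K_i'$ in $L/K_i$ is a small subgroup, hence trivial.

(a) Let $z$ be a limit of flags $z'$. Inclusions pass to the limit, as does
the relation $[L',L']\subseteq K_0'$. So we may assume $z'\subseteq z$. The
images of $K_i'$ and $L'$ in the abelian groups $K_i/K_0$ and $L/K_0$ are
connected and eventually meet every component, so these groups are tori.
Finally $(\fg/\fl)^L\subseteq(\fg/\fl)^{L'}$, which is a quotient of
$(\fg/\fl')^{L'}=0$.

(b) The map is open by the first paragraph, applied at each flag of $U$.
Suppose $z'$ and $gz'$ lie in $U$, and let $H'\subseteq H$ be corresponding
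terms of $z'$ and $z$. Then $g^{-1}H$ lies in $(G/H)^{H'}$, which equals
$(G/H)^H$ by Lemma \ref{lem:fix}. Hence $g\in G_z$, and the map is injective.

(c) The $L'$-representation $\fl/\fl'\subseteq\fg/\fl'$ has no trivial
summand, so its trivial quotient $\fl/(\fl'+\fk)$ is zero.

(d) A proper subgroup of $H$ close to $H$ meets every component, so it has
smaller dimension. With (c), this gives the first statement. Likewise, in any
non-empty subset of $Y_s/G$, a flag whose terms have least total dimension is
isolated.
\end{proof}

\subsection{Sheaves}
\label{subsec:sheaves}
A \emph{sheaf} on $Y_s$ will mean a $G$-equivariant sheaf $M$ of graded
rational vector spaces, with $G$ acting continuously on the \'etal\'e space,
such that $L$ acts trivially on the stalk at $z=(K_0,\ldots,K_s;L)$. The stalk
$M_z$ is then a representation of the finite group $\W_z=G_z/L$.

\begin{lemma}\label{lem:sections}
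The functor $\Gamma$ of invariant global sections is exact and preserves
colimits.
\end{lemma}

\begin{proof}
Since $G_z$ is compact, an invariant germ at $z$ extends to a
$G_z$-invariant section over a slice, and so to a $G$-invariant section over
a tube. The invariant sections thus form a sheaf on $Y_s/G$ with stalks
$M_z^{\W_z}$. Taking invariants of a finite group is exact and preserves
colimits. The same is true of taking sections over a totally disconnected
compact Hausdorff space.
\end{proof}

We will specify a sheaf by giving its stalks, their conjugation maps, and a
rule that \emph{spreads} each $m\in M_z$ to elements $m|_{z'}\in M_{z'}$ for
$z'$ in some slice. The rule is to be transitive and to commute with
conjugation. By Lemma \ref{lem:flags}(b) and the triviality of the
$L$-action, the formula $gz'\mapsto g(m|_{z'})$, for $g$ near $1$, then
defines a section on a neighbourhood of $z$. These sections define the
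topology.

\subsection{The sheaf of rings}
Let $\cE_z$ be the set of elements of $H^2(B(L/K_0))$ that are non-zero on
the subtorus $K_s/K_0$, and put
$$\cO_z=\cE_z^{-1}H^*(B(L/K_0)).$$
In particular $\cO_x=H^*(BT_x)$. A character of $L/K_0$ that is non-trivial on
$K_s$ is non-trivial on nearby subgroups of $K_s$. We may therefore spread
any fraction by pulling back along $L'/K_0'\to L/K_0$. This defines a sheaf of
rings $\cO$ on each $Y_s$.

If $u$ is obtained from $z$ by omitting or repeating vertices, inflation
gives a flat map $\cO_u\to\cO_z$. These maps commute with spreading, so
$Y_\bullet$ is a simplicial ringed space with flat structure maps.

\section{The abelian category}
\label{sec:abelian}

\subsection{The definition}
A \emph{module} $M$ consists of a sheaf of $\cO$-modules $M^s$ on each $Y_s$,
together with transitive maps $a^*M^t\to M^s$ for the simplicial operators
$a:Y_s\to Y_t$. Here $a^*$ includes extension of scalars. We call $M$
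\emph{cartesian} if these maps are isomorphisms; in the language of
\cite{AGtoral} it is quasi-coherent and extended. A cartesian module amounts
to a sheaf of $\cO$-modules on $Y$ with transitive isomorphisms
$$\lambda_{xy}:\cO_{x\leq y}\tensor_{\cO_x}M_x\stackrel{\cong}\lra
\cO_{x\leq y}\tensor_{\cO_y}M_y$$
which together form a map of sheaves on $Y_1$.

For $x=(K,L)$, let $\W_x^e\subseteq\W_x$ be the Weyl group of the maximal
torus $T_x$ in $W_G^e(K)$. Then
$$\W_x/\W_x^e=W_G^d(K)\quad\mbox{and}\quad
R_x:=\cO_x^{\W_x^e}=H^*(BW_G^e(K)).$$
A module $P$ over the twisted group ring $\cO_x[\W_x]$ is \emph{descended} if
$\cO_x\tensor_{R_x}P^{\W_x^e}\to P$ is an isomorphism. Taking invariants
identifies descended modules with $H^*(BW_G^e(K))[W_G^d(K)]$-modules.

\begin{defn}\label{defn:A}
The category $\cA=\cA(G)$ consists of the cartesian modules whose stalks at
all points are descended.
\end{defn}

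Both conditions say that a map between exact, sum preserving functors is an
isomorphism. Hence $\cA$ is closed under kernels, cokernels, extensions and
sums in the category of modules.

\begin{lemma}\label{lem:torsion}
If $M$ is cartesian and $M_y=0$ for all $y>x$, then $M_x$ is torsion.
\end{lemma}

\begin{proof}
Let $\mathfrak p$ be a prime of $\cO_x$ other than the augmentation ideal.
The proper rational subspace $\mathfrak p\cap H^2(BT_x)$ is $H^2(BT_y)$ for
some $y>x$. Then $\cE_{x\leq y}$ is disjoint from $\mathfrak p$, and
$\cE_{x\leq y}^{-1}M_x=0$. So $\mathfrak p$ is not in the support of $M_x$.
\end{proof}

\subsection{Differential graded modules}
Let $\cD$ be the full subcategory of the derived $\infty$-category of DG
modules on the objects with cartesian homology. As for any simplicial ringed
topos with flat structure maps,
$$\cD=\lim_{[s]\in\Delta}D(Y_s),$$
where $D(Y_s)$ is the derived $\infty$-category of DG sheaves of
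$\cO$-modules. So $\cD$ is stable and presentably symmetric monoidal, with
unit $\cO$. Colimits, derived tensor products and duals are formed levelwise,
and mapping spectra are totalizations. The objects with homology in $\cA$ form
a localizing subcategory $\cD_\cA$. The \emph{fibre} of $M$ at $x$ is
$$\phi_xM=\Q\tensor^L_{\cO_x}M_x.$$

\begin{lemma}\label{lem:D}
(a) The unit of $\cD$ is compact.

(b) If $M\in\cD$ and $\phi_xM\simeq0$ for all $x$, then $M\simeq0$.
\end{lemma}

\begin{proof}
(a) By Lemma \ref{lem:sections}, $\map(\cO,M)=\mathrm{Tot}\,\Gamma M^\bullet$,
and $\Gamma M^s$ has homology $\Gamma H_*M^s$. If $s>r$ then every flag in
$Y_s$ is degenerate. Degeneracies induce isomorphisms on stalks of $H_*M$, so
a section killed by all the codegeneracies is zero. Hence
$\mathrm{Tot}=\mathrm{Tot}_r$, which is a finite limit of functors that
preserve colimits.

(b) If $M\not\simeq0$, choose $x$ of largest dimension with $H_*M_x\neq0$.
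This module is torsion by Lemma \ref{lem:torsion}. Having non-zero torsion
homology is preserved on taking the cone of a polynomial generator of
$\cO_x$. Doing so for each generator in turn gives $\phi_xM\not\simeq0$.
\end{proof}

\subsection{Objects attached to one subgroup}
Let $p:Y_{\bullet+1}\to Y_\bullet$ omit the last vertex of a flag, and let
$q:Y_{\bullet+1}\to Y$ retain only that vertex. For a sheaf $I$ of
$\cO$-modules on $Y$, define the module
$$fI=p_*q^*I.$$
A torus has only countably many subtori, so the proper map $p$ has totally
disconnected fibres. By proper base change, $p_*$ and $f$ are exact and
preserve sums.

We regard an $\cO_y[\W_y]$-module $I$ as a sheaf supported on the orbit $Gy$.
In that case, for $z=(x_0\leq\cdots\leq x_s)$,
\begin{equation}\label{eq:f}
(fI)_z=\bigoplus_{y'\in Gy,\ y'\geq x_s}
\cO_{x_0\leq y'}\tensor_{\cO_{y'}}I_{y'}.
\end{equation}
The sum is finite because $W_G(L)$ is.

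\begin{lemma}\label{lem:f}
(a) If $M$ is cartesian then $\Hom(M,fI)=\Hom(M^0,I)$. Similarly
$\map(M,fI)\simeq\map(M^0,I)$ for $M\in\cD$ and a DG sheaf $I$. When $I$ is
supported on $Gy$, the correspondence is given by taking the stalk
$M_y\to(fI)_y=I$, as a map of $\cO_y[\W_y]$-modules.

(b) If $I$ is a DG $\cO_y[\W_y]$-module with torsion homology, then
$fI\in\cD$, and $\phi_xfI\simeq0$ for $x\notin Gy$.
\end{lemma}

\begin{proof}
(a) Maps $M\to p_*q^*I$ correspond to maps $p^*M\to q^*I$, and
$p^*M\cong q^*M^0$ since $M$ is cartesian. Repeating the last vertex is an
extra degeneracy for the augmented simplicial ringed space
$q:Y_{\bullet+1}\to Y$, so $q^*$ is fully faithful. All these functors are
exact, and the same argument applies to derived categories.

(b) By exactness we may assume $I$ is a torsion module. We must show that
$\cO_z\tensor_{\cO_{x_i}}(fI)_{x_i}\to(fI)_z$ is an isomorphism for each $i$.
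Consider the summand of the source indexed by $y'=(K',L)\geq x_i$.

If $y'\not\geq x_s$, some character of $L/K'$ is non-trivial on $K_s$. Its
class is invertible in $\cO_z$ and locally nilpotent on $I_{y'}$, so the
summand vanishes. If $y'\geq x_s$, an element of $\cE_{x_0\leq y'}$ either
lies in $\cE_z$ or is inflated from $\cE_{x_i\leq y'}$. Hence
$\cO_z\tensor_{\cO_{x_i}}\cO_{x_i\leq y'}=\cO_{x_0\leq y'}$, and the summand
maps isomorphically to the corresponding one in (\ref{eq:f}).

Finally, if $x\notin Gy$ then on each summand of $(fI)_x$ some element of
$H^2(BT_x)$ is invertible, so the fibre vanishes.
\end{proof}

\subsection{Coherent objects}
An $\cO_x[\W_x]$-module $P$ extends to a sheaf $\widetilde P$ on a tube around
$x$, with stalks $\cO_{x'}\tensor_{\cO_x}P$ on the slice. The ring $\cO_x$ is
Noetherian, and $\cO_x\to\cO_{x'}$ is flat by Lemma \ref{lem:flags}(c). So the
relations among finitely many germs of $\cO$ at $x$ are finitely generated,
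and they generate the relations nearby. In other words, $\cO$ is a coherent
sheaf of rings on $Y$.

It follows that the \emph{coherent} (locally finitely presented) sheaves on
$Y$ are closed under kernels, cokernels and extensions. If $C$ is coherent
then $\sHom(C,M)$ has stalks $\Hom_{\cO_x}(C_x,M_x)$. Extending the identity
of $C_x$ to an invariant section shows that $C\cong\widetilde{C_x}$ on a small
tube. We call a cartesian module $C$ coherent if $C^0$ is.

\begin{lemma}\label{lem:coh}
(a) If $C\in\cA$ is coherent then $\Hom_\cA(C,-)$ preserves filtered
colimits.

(b) Let $M\in\cD$. Suppose each point has a tube on which
$M^0\simeq\widetilde P$, for a DG module $P$ with finitely generated homology.
Then $M$ is dualizable and compact, and $H_*M$ is coherent. This applies in
particular to coherent objects of $\cA$.
\end{lemma}

\begin{proof}
(a) The group $\Hom_\cA(C,M)$ is the equalizer of two maps from
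$\Gamma\sHom(C^0,M^0)$ to $\Gamma\sHom(C^1,M^1)$. Both $C^0$ and $C^1$ are
locally finitely presented, so Lemma \ref{lem:sections} applies.

(b) Coherence follows from flatness. The Noetherian ring $\cO_x[\W_x]$ has
finite global dimension, so $P$ is perfect and hence dualizable. By
Lemma \ref{lem:flags}, $Y$ is a finite disjoint union of invariant clopen
sets, each lying in one of the given tubes. So $M^0$ is dualizable, as are its
pullbacks $M^s$, and therefore $M$. Compactness follows from
Lemma \ref{lem:D}(a).
\end{proof}

\section{Borel cochains}
\label{sec:borel}

To obtain objects of $\cD$ from $G$-spaces we need a rational substitute for
the Cartan model.

\subsection{A strict model}
Consider pairs $(T,Z)$ of a torus and a $T$-space. A map of pairs is a
homomorphism of tori together with an equivariant map.

\begin{lemma}\label{lem:cartan}
There is a contravariant functor $(T,Z)\mapsto\Omega_T(Z)$ to commutative DG
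algebras, with a natural algebra map $H^*(BT)\to\Omega_T(Z)$, such that:

(a) for $t\in T$, the self-map $(1,t)$ of $(T,Z)$ induces the identity;

(b) if $Z$ has the homotopy type of a finite $T$-complex, then $\Omega_T(Z)$
is naturally quasi-isomorphic to the polynomial forms on the Borel
construction, and its cohomology is $H_T^*(Z)$ as an $H^*(BT)$-algebra.
\end{lemma}

\begin{proof}
Fix a $\Q$-linear map $\rho:\R\to\Q$ with $\rho(1)=1$. It gives a natural map
$\rho$ from $\ft=\pi_1T\tensor\R$ to $\ft_\Q=\pi_1T\tensor\Q$. For
$J\subseteq T$, let $J_\bullet\subseteq\Sing J$ be the simplicial group of
affine simplices
$$g(t_0,\ldots,t_n)=\exp\Big(\sum t_iv_i\Big),\qquad v_i\in\ft,$$
with values in $J$. The inclusion is a weak equivalence: both sides have
components $\pi_0J$, and both identity components are quotients of
contractible simplicial groups by $\pi_1J$.

Let $\Con=A^1_{PL}(\Delta^\bullet)\tensor\ft_\Q$, the contractible simplicial
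vector space of polynomial connections. Since $\sum dt_i=0$, the formula
$$\theta(g)=\sum\rho(v_i)\,dt_i$$
defines a homomorphism $T_\bullet\to\Con$. Let $T_\bullet$ act on $\Con$ by
translation through $\theta$, and put
$$B(T,Z)=(\Sing Z\times\Con)/T_\bullet,\qquad
\Omega_T(Z)=A_{PL}(B(T,Z)).$$
Send $\alpha\in H^2(BT)=\ft_\Q^*$ to the closed form whose value on the
simplex $[\sigma,c]$ is $\alpha(dc)$. This is well defined because
$d\theta(g)=0$. Everything is functorial, and (a) holds because $\theta$
vanishes on constant simplices.

For (b), let $E=ET_\bullet$. The simplicial set
$(\Sing Z\times\Con\times E)/T_\bullet$ is a model for the Borel construction.
We show that its projection to $B(T,Z)$ is a rational cohomology isomorphism.
Both functors preserve $T$-homotopies. Both have Mayer--Vietoris sequences for
invariant open covers. For $B(T,Z)$ this is the usual barycentric subdivision
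argument. It applies because $\rho$ is $\Q$-linear, so that simplices of
$B(T,Z)$ can be pulled back along all rational affine maps of standard
simplices.

We may therefore take $Z$ to be an orbit $Q=T/J$. The group
$Q_\bullet=T_\bullet/J_\bullet$ acts freely on $\Sing Q$, and the projection
is a map of bundles over $(\Sing Q)/Q_\bullet$. On fibres it is
$$(\Con\times E)/J_\bullet\lra\Con/\theta(J_\bullet),$$
the map of classifying spaces induced by $J_\bullet\to\theta(J_\bullet)$. Now
$\theta(J_n)=\fj_\Q^{n+1}/\fj_\Q$, so $\theta(J_\bullet)$ is a $K(\fj_\Q,1)$,
and $\theta$ induces the inclusion $\pi_1J\to\fj_\Q$. The map on fibres is
thus the rationalization $BJ\to K(\fj_\Q,2)$, as required.

When $J=T$, Stokes' theorem shows that the forms $\alpha(dc)$ represent the
fundamental classes of $K(\ft_\Q,2)$. This identifies the algebra structure.
\end{proof}

\subsection{The functor}
For a finite $G$-complex $X$ and a flag $z=(K_0,\ldots,K_s;L)$, put
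$$A(X)_z=\cE_z^{-1}\,\Omega_{L/K_0}(X^{K_s}).$$
Conjugation acts by functoriality, and $L$ acts trivially by
Lemma \ref{lem:cartan}(a). Spreading and the simplicial structure are induced
by the maps of pairs
$$(L'/K_0',X^{K_s'})\lra(L/K_0,X^{K_s})\lra(L/K_i,X^{K_j})\qquad(i\leq j).$$
For the first, we take a slice on which $X^{K'_s}=X^{K_s}$
(Lemma \ref{lem:fix}). All the required compatibilities already hold for the
pairs. Thus $A(X)$ is a commutative algebra in DG modules, contravariant in
$X$.

\begin{prop}\label{prop:F}
There is a colimit preserving symmetric monoidal functor $F:\Sp^G_\Q\to\cD$
which takes the dual $DX_+$ to $A(X)$ for each finite $G$-complex $X$. Its
values lie in $\cD_\cA$, and its values on compact objects have coherent
homology.
\end{prop}

\begin{proof}
For each vertex $x_i$ of $z$, (T2) gives quasi-isomorphisms
$$\cO_z\tensor_{\cO_{x_i}}\Omega_{L/K_i}(X^{K_i})\lra
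\cE_z^{-1}\Omega_{L/K_0}(X^{K_i})\lra\cE_z^{-1}\Omega_{L/K_0}(X^{K_s}).$$
So $A(X)$ lies in $\cD$, and by (T3) it lies in $\cD_\cA$. By (T2) again,
spreading gives a quasi-isomorphism $\widetilde{A(X)_x}\to A(X)^0$ on a tube
around $x$. By Lemma \ref{lem:coh}, $A(X)$ is dualizable with coherent
homology.

Looking at stalks, we see that $A$ inverts $G$-homotopy equivalences and takes
finite homotopy colimits to limits. By (T2) it takes finite products to tensor
products, which are the coproducts of commutative algebras. Hence
$X\mapsto A(X)^\vee$ is a symmetric monoidal functor on the $\infty$-category
of finite $G$-complexes, and it preserves finite colimits. It extends by
filtered colimits to all $G$-spaces, and to based $G$-spaces because $\cD$ is
pointed.

The image of a representation sphere $S^V$ is dualizable. The stalks of its
dual have homology $\tilde H^*_{L/K}(S^{V^K})$, which is free of rank one by
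the Thom isomorphism. The evaluation map is therefore an equivalence, so the
object is invertible. By (T4) the functor extends to $G$-spectra, and it
factors through $\Sp^G_\Q$ since $\cD$ is rational. The last sentence of the
proposition follows because the spectra $DG/H_+$ are compact generators.
\end{proof}

\section{Models}
\label{sec:models}

We show that $\cD_\cA$ is equivalent both to $\Sp^G_\Q$ and to the derived
category of DG-$\cA$.

\subsection{One subgroup at a time}
Fix a point $y=(K,L)$, and abbreviate $W=W_G(K)$, $T=T_y$ and $R=R_y$. Let
$\cF$ be the family of conjugates of proper subgroups of $K$, and put
$$E_K=DG/K_+\wedge\tilde E\cF.$$
This is coinduced from the $K$-spectrum $\tilde E\cP$, where $\cP$ denotes the
family of proper subgroups. So $\pi_*^GE_K=\pi_*\Phi^KS^0=\Q$, generated by
the unit $S^0\to E_K$.

\begin{lemma}\label{lem:gen}
The spectra $E_K$ generate $\Sp_\Q^G$ as a localizing subcategory.
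\end{lemma}

\begin{proof}
By induction we may assume this for proper subgroups $H$. By the Wirthm\"uller
isomorphism, coinduction from $H$ preserves sums and has $G/H_+$ in its image.
It takes the $H$-spectrum $E_K$ to the $G$-spectrum $E_K$. So the subcategory
contains each such $G/H_+$, and hence $E\cP_+$. It also contains
$E_G=\tilde E\cP$, and hence $S^0$.
\end{proof}

\begin{prop}\label{prop:key}
We have $F(E_K)\simeq f(\cO_y\tensor_R\Q[W^d])$. For every $M\in\cD_\cA$,
$$\map(\cO,F(E_K)\tensor M)\simeq\phi_yM.$$
\end{prop}

\begin{proof}
Put $P=F(E_K)=A(G/K)\tensor F(\tilde E\cF)$. For $x=(K',L')$, (T2) gives a
natural isomorphism $H_*\phi_xF(X_+)\cong H_*(X^{K'})$ for finite complexes
$X$, and therefore for all $G$-complexes. So
$$H_*\phi_xP=H^*((G/K)^{K'})\tensor\tilde H_*(\tilde E\cF^{K'}),$$
which vanishes unless $x\in Gy$.

Since $E\cF^K$ is empty, $F(E\cF_+)_y\simeq0$, and so
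$P_y\simeq A(G/K)_y=\Omega_T(W)$. By (T3), its $\W_y^e$-invariants have
cohomology $H^*_{W^e}(W)=H^0(W^d)$. The vertices of $B(T,W)$ are the points of
$T\backslash W$. Evaluating forms at the vertices in
$\W_y\subseteq T\backslash W$ therefore gives a quasi-isomorphism of
$R[W^d]$-modules from these invariants to the regular representation
$\Q[W^d]$. As $H_T^*(W)$ is descended,
$$P_y\simeq\cO_y\tensor_R\Q[W^d].$$

In particular $(P\tensor M)_y$ has torsion homology. Lemma \ref{lem:f} gives a
map $P\tensor M\to f((P\tensor M)_y)$ which is the identity at $y$. The fibres
of both sides vanish off $Gy$, so it is an equivalence by
Lemma \ref{lem:D}(b). Taking $M=\cO$ gives the first statement. For the
second, Lemma \ref{lem:f}(a) gives
$$\map(\cO,P\tensor M)\simeq(\Q[W^d]\tensor^L_RM_y)^{\W_y}
\simeq\Q\tensor^L_RM_y^{\W_y^e}\simeq\phi_yM,$$
where the last step holds because $H_*M_y$ is descended.
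\end{proof}

\subsection{From spectra to sheaves}

\begin{thm}\label{thm:F}
The functor $F:\Sp^G_\Q\to\cD_\cA$ is an equivalence.
\end{thm}

\begin{proof}
Consider the map $\pi_*^GZ\to[\cO,FZ]_*$. For $Z=E_K$ both sides are $\Q$, by
Proposition \ref{prop:key} with $M=\cO$. The unit maps to $1\in H^0_T(W)$, so
the map is an isomorphism. By Lemmas \ref{lem:D}(a) and \ref{lem:gen} it is an
isomorphism for all $Z$. Replacing $Z$ by $DX\wedge Z$ shows that
$[X,Z]_*\cong[FX,FZ]_*$ for finite $X$, and hence for all $X$. Thus $F$ is
fully faithful.

Given an object of $\cD_\cA$, let $M$ be the cofibre of its counit for $F$ and
the right adjoint of $F$. Then $M\in\cD_\cA$ and $[FX,M]_*=0$ for all $X$. By
duality $[\cO,FX\tensor M]_*=0$ for finite $X$, and by Lemma \ref{lem:D}(a)
this holds for all $X$. Taking $X=E_K$, we find that all the fibres of $M$
vanish. So $M\simeq0$, and $F$ is essentially surjective.
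\end{proof}

\subsection{Homological algebra}
Theorem \ref{thm:F} shows that every object of $\cA$ is $H_*FX$ for some $X$.
Writing $X$ as a filtered colimit of compact objects, we see that \emph{every
object of $\cA$ is a filtered colimit of coherent objects}. In particular
$\cA$ is a Grothendieck category.

For a torsion $R[W^d]$-module $I$, write $f_yI=f(\cO_y\tensor_RI)$. This lies
in $\cA$. Indeed, Propositions \ref{prop:F} and \ref{prop:key} show it for
$I=\Q[W^d]$, and any torsion module is built from this one by shifts, sums,
retracts, extensions and unions. For $M\in\cA$, Lemma \ref{lem:f} gives
\begin{equation}\label{eq:hom}
\Hom_\cA(M,f_yI)=\Hom_{R[W^d]}(M_y^{\W^e_y},I).
\end{equation}
So $f_yI$ is injective if $I$ is, and we then call it a \emph{standard
injective}.

\begin{lemma}\label{lem:devissage}
Every object of $\cA$ is obtained from sums of standard injectives in a number
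of steps bounded in terms of $G$, where a step passes from two terms of a
short exact sequence in $\cA$ to the third.
\end{lemma}

\begin{proof}
Suppose $M$ vanishes at all points of dimension greater than $n$. By
Lemma \ref{lem:flags}(d), the points of dimension at least $n$ form a closed
set, in which the orbits $Gy$ of dimension $n$ points are open. The
restriction of $M^0$ to this closed set is therefore $\bigoplus_yM_y$, with
one $y$ from each such orbit. Each $M_y$ is torsion by
Lemma \ref{lem:torsion}.

Lemma \ref{lem:f}(a) gives a map $M\to\bigoplus_yf(M_y)$ in $\cA$. By
(\ref{eq:f}), its kernel and cokernel vanish at points of dimension at least
$n$. A torsion $R[W^d]$-module has a resolution of length at most $r$ by
torsion injectives, so the target has such a resolution by sums of standard
injectives. The lemma follows by induction on $n\leq\dim G$.
\end{proof}

\begin{lemma}\label{lem:ext}
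Let $C\in\cA$ be coherent. If $J$ is a sum of injectives then
$\Ext^i_\cA(C,J)=0$ for $i>0$. Moreover $\Ext_\cA^i(C,-)=0$ for large $i$.
\end{lemma}

\begin{proof}
A class in $\Ext^i(C,J)$ is killed by some epimorphism $P\to C$. Since $P$ is
a filtered colimit of coherent objects, Lemma \ref{lem:coh}(a) lets us take
$P$ coherent. The class then comes from $\Ext^{i-1}(C',J)$, where $C'$ is the
kernel, which is coherent. If $i=1$, a map $C'\to J$ factors through a finite
sum of injectives, so it extends over $P$ and the class is zero. For $i>1$ use
induction. The second statement now follows from Lemma \ref{lem:devissage}.
\end{proof}

\subsection{The Quillen equivalence}
Since $\cA$ is a Grothendieck category, the monomorphisms and homology
isomorphisms define a combinatorial model structure on DG-$\cA$. This follows
from Smith's theorem exactly as for chain complexes
\cite[1.7 and 3.13]{Beke}. The underlying object of a fibrant object is
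injective, as one sees by lifting against inclusions of cones. Write $D(\cA)$
for the underlying stable $\infty$-category. Inclusion gives a colimit
preserving functor $\iota:D(\cA)\to\cD_\cA$.

\begin{prop}\label{prop:iota}
The functor $\iota$ is an equivalence.
\end{prop}

\begin{proof}
Let $C\in\cA$ be coherent, and let $N$ be an acyclic DG object whose
underlying object is a sum of injectives. Its cycles fit into an exact
sequence $0\to Z\to N\to\Sigma Z\to0$. By Lemma \ref{lem:ext},
$\Ext^i(C,\Sigma Z)\cong\Ext^{i+1}(C,Z)$ for $i>0$, and these graded groups
vanish for large $i$. So they all vanish, and $\Hom(C,N)$ is acyclic.

Applying this to the cone of a fibrant replacement, we find
$$[C,M]_*=H_*\Hom_\cA(C,M)$$
whenever the underlying object of $M$ is a sum of injectives. This includes
all sums of fibrant objects, so $C$ is compact in $D(\cA)$. Its image
$\iota C$ is compact by Lemma \ref{lem:coh}(b).

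It follows that the objects $M$ for which
$$[C,M]_*\lra[\iota C,\iota M]_*$$
is an isomorphism form a localizing subcategory. It contains each standard
injective $f_yI$, since (\ref{eq:hom}) and Lemma \ref{lem:f}(a) identify both
sides with $\Hom_{R[W^d]}(C_y^{\W_y^e},I)$. By Lemma \ref{lem:devissage} it
contains $\cA$. Every DG object is an extension of its boundaries by its
cycles, so the subcategory is all of $D(\cA)$.

The coherent objects generate $\cA$ under filtered colimits, so they generate
$D(\cA)$. Hence $\iota$ is fully faithful. Its image is localizing, and
contains each $F(E_K)$ by Proposition \ref{prop:key}. These generate $\cD_\cA$
by Lemma \ref{lem:gen} and Theorem \ref{thm:F}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:F} and Proposition \ref{prop:iota} give
$\Sp^G_\Q\simeq\cD_\cA\simeq D(\cA)$. Now apply (T5).
\end{proof}

\section{The blocks for $SU(3)$}
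\label{sec:su3}

Now let $G=SU(3)$. Write $\T$ for its maximal torus and $Z$ for the centre of
$U(2)$. We explain how Definition \ref{defn:A} relates to the description in
\cite{su3q}.

\subsection{The partition}
A partition of $Y$ into invariant clopen sets, with no order relations between
them, splits $Y_\bullet$. It therefore splits $\cA(G)$ as a product. By
Lemma \ref{lem:fix}, the dimension of $\mathrm{End}(\C^3)^K$ is locally
constant. Since $L$ is generated by $K$ and the identity component of the
centre of $L$, we obtain three parts.

\emph{$K$ is abelian.} Here $L$ is a maximal torus, and this part of $Y$ is
$G\times_{N_G(\T)}\sub(\T)$. This is the toral block.

\emph{$\C^3$ has a simple summand of dimension $2$.} Here $K$ lies in a unique
conjugate of $U(2)$, and in $U(2)$ we have $L=KZ$. This part is induced from
$U(2)$. It divides into six blocks according to the image of $K$ in $SO(3)$.
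There is a 1-dimensional block for each of $SO(3)$, $A_5$, $\Sigma_4$, $A_4$
and the four-group. The larger dihedral groups and $O(2)$ give a
2-dimensional block.

\emph{$\C^3$ is simple.} Here $L=K$ and $\cO=\Q$, so the model consists of
sheaves of vector spaces. This part contains the 1-dimensional blocks of
$\T\rtimes C_3$ and $\T\rtimes\Sigma_3$, and the singleton blocks. The model
for a singleton is the category of $\Q[W_G(K)]$-modules.

The equivalence does not depend on a list of the singletons, and we do not
rederive the table in \cite[Theorem 4.3]{su3q}. Some of its entries need
amending; for example, the centre of $SU(3)$ shows that $W_G(SO(3))\neq1$.

\subsection{Standard models}
The standard models \cite{gq1,t2wqmixed,AGs,AGtoral} are written with products
of rings in place of sheaves. After splitting off finitely many singletons,
each positive dimensional block above has the form $G\times_{N_G(H)}V$. Here
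$H$ is the dominant subgroup and $V$ is a space of subgroups $K$ of $H$. Each
$K$ determines $L$, and each identity component $C=K_e$ is normal in $H$.

An object of the standard model has, for each such $C$, a module $N^C$ over
$\cO_{\cF/C}=\prod_{(K),\,K_e=C}\cO_K$. For $C\subseteq C'$ it has transitive
isomorphisms
$$\beta_{CC'}:\cE_{C'}^{-1}N^C\stackrel{\cong}\lra
\cE_{C'}^{-1}\cO_{\cF/C}\tensor_{\cO_{\cF/C'}}N^{C'}.$$
The set $\cE_{C'}$ consists of Euler classes and idempotents. These are
sections of $\cO$. Inverting them turns $\cO_K$ into $\cO_{K\leq KC'}$ if $K$
is cotoral in $KC'$, and into zero otherwise. On the toral block the summands
at individual subgroups are also required to be descended.

Two points need to be made precise. First, the idempotents let us regard
$\cO_{\cF/C}$ and $N^C$ as sheaves on $V_C=\{K\in V\mid K\supseteq C\}$. We
take equivariance for the component structure to mean that this system of
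sheaves is $N_G(H)$-equivariant, as in Subsection \ref{subsec:sheaves}.
Second, the toral block involves infinitely many circles $C$, and we read its
continuity requirement as being uniform in $C$:
\begin{itemize}
\item[(U)] If $v\in N^\T$ and $\beta_{1\T}(n/e)=1\tensor v$, then for all but
finitely many circles $C$ we have $\beta_{1C}(n/e)=1\tensor v_C$ for some
$v_C\in N^C$.
\end{itemize}
This makes sense because any $e\in\cE_\T$ lies in $\cE_C$ for almost all $C$.

\begin{remark}
Condition (U) cannot be omitted, even for the group $\T$. Choose a non-zero
standard injective $J_C$ at each circle $C$. In $\cO\oplus\bigoplus_CJ_C$,
change each $\beta_{1C}$ so that $(1,0)\mapsto(1,a_C)$, with $a_C$ not of the
form $1\tensor b$. Transitivity survives, since inverting $\cE_\T$ kills
$J_C$. The result fails (U), so it is a non-split extension of $\cO$ by a sum
of injectives. If it were allowed, $\cO$ would not be compact in the derived
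category, and so could not model the sphere.
\end{remark}

\begin{prop}
On each of these blocks, $\cA(G)$ is equivalent to the standard model just
described.
\end{prop}

\begin{proof}
Given $M$, take $N^C=\cO_{\cF/C}\tensor_\cO M|_{V_C}$. Obtain $\beta_{CC'}$ by
pulling $\lambda$ back along the continuous map $K\mapsto(K\leq KC')$.

Conversely, given $(N,\beta)$, put $M_K=(N^{K_e})_K$, and let $\lambda_{KK'}$
be the stalk of $\beta_{K_eK'_e}$ at $K$. For $C\subseteq K$, the stalk of
$\beta_{CK_e}$ is an isomorphism
$$(N^C)_K\cong(\cO_{\cF/C})_K\tensor_{\cO_K}M_K.$$
In these terms the stalk of $\beta_{CC'}$ at $K$ is
$1\tensor\lambda_{K,KC'}$. To see this, factor $C\subseteq K_eC'$ through
$K_e$ and through $C'$.

Spread $m\in M_K$ to nearby subgroups with identity component $C$ by using the
germ $1\tensor m$ of $N^C$. The formula for $\beta_{CC'}(1\tensor m)$ is an
equation of germs, so it persists on a neighbourhood of $K$. This says that
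spreading is transitive, and that $\lambda$ is continuous, along subgroups
with identity components $C$ and $C'$. Where only finitely many identity
components occur, we may intersect these neighbourhoods. The displayed
isomorphism then shows that the two constructions are inverse.

There remain the flags ending in $\T$ in the toral block. Suppose $M\in\cA$
and $v\in M_\T$. We may take the element $n$ in (U) to be a section of $M$.
The equation $\lambda_{KK'}(n)=e\tensor v|_{K'}$ holds when $K'=\T$, and so by
compactness whenever $K'$ is near $\T$. For almost all circles $C$ this covers
every $K'\supseteq C$, which proves (U).

Conversely, assume (U). Since inflation is injective, transitivity gives
$\beta_{C\T}(v_C)=1\tensor v$, and we use the sections $v_C$ to spread $v$. An
equation $\lambda_{K\T}(m)=\sum a_i\tensor v_i$ gives
$1\tensor m=\sum a_in_i/e_i$ in $N^1$ near $K$, after inverting a single Euler
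class. That class lies in $\cE_C$ for almost all $C$. Applying $\beta_{1C}$
shows that one neighbourhood serves for all these circles. The finitely many
others are handled as before.
\end{proof}

\end{document}
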